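\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bAT}{\beta_{\mathrm{AT}}}
\newcommand{\FRS}{F_{\mathrm{RS}}}
\DeclareMathOperator{\sech}{sech}

\begin{document}
\title{A single critical temperature in every field for mixed $p$-spin glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Replica Symmetric (RS) phase of mixed $p$-spin glasses with Ising spins in a uniform magnetic field. We prove that for every mixture and every field strength $B$ there is a single critical temperature: the Parisi measure is a point mass if and only if $T\geq T_c(B)$. The function $T_c$ is positive and continuous, it marks the first singularity of the free energy, and it is determined by explicit Gaussian integrals. The result includes the models for which the de Almeida--Thouless (AT) criterion is known to fail. We also prove that in positive field the generalized AT line of every model is a real analytic curve, which answers a question of Jagannath and Tobasco, and that the RS equation never has more than one AT-stable solution. It matters that $B$ is held fixed. When $B/T$ is held fixed instead, we give a model in which replica symmetry is lost on cooling and then regained.
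\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the temperatures and fields at which the Parisi functional is minimized by a point mass. A \emph{model} is a nonzero power series $\xi_0(t)=\sum_{p\geq2}\beta_p^2t^p$ with radius of convergence greater than one. Given $\beta>0$ and $h\geq0$, put $\xi=\beta^2\xi_0$. For a probability measure $\mu$ on $[0,1]$, let
\[
\cP(\mu)=u(0,h)-\frac12\int_0^1\xi''(s)\,\mu[0,s]\,s\,ds,
\]
where $u$ is the weak solution of
\[
u_t+\frac{\xi''(t)}{2}\left(u_{xx}+\mu[0,t]\,u_x^2\right)=0,\qquad u(1,x)=\log\cosh x.
\]
Set $F(\beta,h)=\min_\mu\cP(\mu)$. The minimizer is unique \cite{AC} and is called the \emph{Parisi measure}. We write $RS$ for the set of $(\beta,h)$ at which it is a point mass. Elsewhere replica symmetry is said to be broken.

The parameter $h$ is the magnetic field divided by the temperature $T=1/\beta$. Cooling in a field $B$ therefore moves $(\beta,h)$ outward along the ray $h=\beta B$. The customary phase diagram shows a curve $T_c(B)$ with $RS$ on one side of it. Jagannath and Tobasco \cite{JT} conjectured that this curve is given, for all models, by an analogue of the de Almeida--Thouless condition. Their conjecture holds for the Sherrington--Kirkpatrick (SK) model \cite{L1}, but it is false in general \cite{MS}. For a general model in a nonzero field it has not been known, as far as we are aware, whether there is such a curve at all, or even whether $RS$ is connected. We show that the curve always exists, and we identify it.

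\subsection{Statement of main results}

Our main result is the following.

\begin{theorem}\label{thm:main}
For any model $\xi_0$ there is a continuous function $\beta_c:[0,\infty)\to(0,\infty)$ such that
\[
RS=\{(\beta,\beta B):\ B\geq0,\ 0<\beta\leq\beta_c(B)\}.
\]
For each $B$, the function $\beta\mapsto F(\beta,\beta B)$ is real analytic on $(0,\beta_c(B))$ and is not analytic at $\beta_c(B)$.
\end{theorem}

Thus $RS$ is star-shaped about the origin, and once replica symmetry is broken, no further cooling restores it.

To identify $\beta_c$ we need some definitions. Let $Z$ be a standard Gaussian. For $q\in[0,1]$ put
\begin{equation}\label{eq:defs}
X=h+\sqrt{\xi'(q)}\,Z,\qquad f(q)=\E\tanh^2X-q,\qquad \alpha(q)=\xi''(q)\,\E\sech^4X.
\end{equation}
A \emph{root} is a zero of $f$. A root $q$ is \emph{stable} if $\alpha(q)\leq1$. As in \cite{JT}, $\alpha(\beta,h)$ denotes the minimum of $\alpha(q)$ over all roots, and the set $\{\alpha(\beta,h)=1\}$ is the \emph{generalized AT line}.

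\begin{theorem}\label{thm:AT}
For any model and any $(\beta,h)$ there is at most one stable root. There is a real analytic function $\bAT:(0,\infty)\to(0,\infty)$ such that, for $B>0$,
\[
\alpha(\beta,\beta B)\ \text{ is }\ <1,\ =1,\ >1\quad\text{according as}\quad \beta<\bAT(B),\ \ \beta=\bAT(B),\ \ \beta>\bAT(B).
\]
Along the ray $h=\beta B$, the stable root $q(\beta)$ is analytic and strictly increasing on $(0,\bAT(B)]$. When $h=0$, no positive root is stable.
\end{theorem}

For $B=0$ we accordingly set $q(\beta)=0$ and $\bAT(0)=\xi_0''(0)^{-1/2}$. If $\xi_0''(0)=0$, the condition $\beta\leq\bAT(0)$ is vacuous.

\begin{remark}
Question 8.15 of \cite{JT} asks whether the generalized AT line is a curve. Theorem \ref{thm:AT} answers this for all models. The SK case is due to Lopatto \cite{L1}. Question 8.14 of \cite{JT} asks where the root is unique. We do not count the unstable roots, but we show that uniqueness always holds among the stable ones, and only these can carry a Parisi measure.
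\end{remark}

For $x\in\R$ and $\sigma\geq0$, let
\begin{equation}\label{eq:gamma}
\gamma(x,\sigma)=1-e^{-\sigma/2}\sech(x)\,\E\sech(x+\sqrt\sigma Z).
\end{equation}
Given a root $q$ and $t\in[q,1]$, define
\begin{equation}\label{eq:GammaV}
\Gamma(t)=\E\,\gamma\big(X,\xi'(t)-\xi'(q)\big),\qquad V(t)=\int_q^t\xi_0''(r)\,(\Gamma(r)-r)\,dr.
\end{equation}
When $B$ is fixed and $\beta\leq\bAT(B)$, we write $\Gamma(\beta,t)$ and $V(\beta,t)$ for these functions at $h=\beta B$ and $q=q(\beta)$. The next result is the monotonicity principle behind Theorem \ref{thm:main}.

\begin{theorem}\label{thm:mono}
For any model, any $B\geq0$, any $\beta\leq\bAT(B)$ and any $t\in(q(\beta),1]$,
\[
\partial_\beta\Gamma(\beta,t)>0\qquad\text{and}\qquad\partial_\beta V(\beta,t)>0.
\]
The critical point $\beta_c(B)$ is the largest $\beta\leq\bAT(B)$ for which $V(\beta,\cdot)\leq0$ on $[q(\beta),1]$.
\end{theorem}

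This gives the following description of the transition. Write
\begin{equation}\label{eq:FRS}
\FRS(\beta)=\cP(\delta_{q})=\E\log\cosh X+\tfrac12\big(\xi(1)-\xi(q)-(1-q)\xi'(q)\big),\qquad q=q(\beta).
\end{equation}

\begin{corollary}\label{cor:lines}
Fix a model and $B\geq0$.
\begin{enumerate}
\item If $\bAT<\infty$, then $\beta_c=\bAT$ if and only if $V(\bAT,\cdot)\leq0$. In particular, the conjecture $RS=\{\alpha\leq1\}$ holds in $\{h>0\}$ if and only if $RS$ contains the curve $\{\alpha=1,\ h>0\}$.
\item There is $\beta_d\in(0,\beta_c]$ such that $V(\beta,\cdot)$ is strictly decreasing for $\beta<\beta_d$, and has a local maximum in $(q(\beta),1)$ for $\beta_d<\beta\leq\bAT$.
\item If $\beta_c<\bAT$, then $\beta_d<\beta_c$, and $\FRS(\beta)-F(\beta,\beta B)$ lies between two positive multiples of $(\beta-\beta_c)^2$ as $\beta\downarrow\beta_c$.
\end{enumerate}
\end{corollary}

\begin{remark}
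In physical terms, $-V$ is proportional to the replica symmetric Franz--Parisi potential \cite{FP}, and $1/\beta_d$ is the predicted dynamical temperature. So the dynamical, static and AT temperatures are each well defined in every field, and they occur in this order. We prove nothing about dynamics, and we do not determine the Parisi measure for $\beta>\beta_c$.
\end{remark}

Finally, rays cannot be replaced by the horizontal lines of the $(\beta,h)$ plane.

\begin{proposition}\label{prop:reentrant}
There are $\lambda>0$, $P\in\mathbb N$ and $h>0$ such that, for the model $\xi_0(t)=t^2/2+\lambda t^P$, the point $(\beta,h)$ belongs to $RS$ for all small $\beta$ and for $\beta=2$, but not for $\beta=1$.
\end{proposition}

\subsection{Outline of proofs of main results and discussion}

\subsubsection{Two competing effects}
By the optimality conditions of \cite{JT}, a point is in $RS$ exactly when it has a stable root with $V\leq0$. Cooling strengthens the interaction, which raises $\Gamma$. However, it also raises $q$, and hence the variance of $X$. This acts as an additional random field, and it lowers $\Gamma$. The rate $\eta$ of the second effect involves $\xi''(q)$, which can be arbitrarily large.

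\subsubsection{The cooling argument}
The main observation is that stability bounds $\eta$ by a ratio $\kappa$ of two Gaussian integrals in which the model does not appear. We also show that $\gamma$ is a convex function of $\tanh^2x$. Because of this, $\kappa$ is just small enough for Chebyshev's correlation inequality to decide the competition, for all $t$ at once.

\subsubsection{The AT line}
We must also show that the stable root crosses the level $\alpha=1$ only upward. This reduces to a single inequality for Gaussian moments of hyperbolic functions. Three integrations by parts express these moments through three averages of one function, and the averages can be compared. A continuation argument then connects every stable root to high temperature, where the root is unique.

\subsubsection{Outline of paper}
Sect.\ \ref{sec:background} reviews earlier work, and Sect.\ \ref{sec:RS} contains preliminaries on the RS phase. The moment inequality is proved in Sect.\ \ref{sec:moment}, and Theorem \ref{thm:AT} in Sect.\ \ref{sec:AT}. Theorems \ref{thm:main} and \ref{thm:mono} and Corollary \ref{cor:lines} are proved in Sect.\ \ref{sec:cooling}, and Proposition \ref{prop:reentrant} in Sect.\ \ref{sec:reentrant}. Sect.\ \ref{sec:appendix} collects three elementary facts.

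\section{Background and relation to previous results}\label{sec:background}

Let $H_N$ be the centered Gaussian process on $\{-1,1\}^N$ with covariance $N\xi_0(\sigma^1\cdot\sigma^2/N)$. The Parisi formula, proved by Talagrand \cite{T06} and Panchenko \cite{P}, states that
\begin{equation}\label{eq:parisi}
\lim_{N\to\infty}\frac1N\E\log\sum_\sigma\exp\Big(\beta H_N(\sigma)+\beta B\sum_i\sigma_i\Big)=\log2+F(\beta,\beta B).
\end{equation}
So Theorem \ref{thm:main} says that the replica symmetric formula for the free energy is correct exactly for $\beta\leq\beta_c(B)$.

For the SK model, the phase boundary was predicted by de Almeida and Thouless \cite{AT}. Toninelli \cite{Ton} proved that replica symmetry is broken beyond their line, and Lopatto \cite{L1} proved that it holds up to the line. Uniqueness of the root for $h>0$ in this model is due to Guerra and Lata\l a; see \cite[Proposition 1.3.8]{T11}. The Parisi measure beyond the line is described in \cite{L2}.

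For general models, Jagannath and Tobasco \cite{JT}, and independently Chen \cite{C17}, derived the optimality conditions on which our work rests. It is shown in \cite{JT} that $RS\subset\{\alpha\leq1\}$, with equality outside a bounded set if $h$ is bounded away from zero. In our notation, this gives $\beta_c(B)=\bAT(B)$ for large $B$. Mourrat and Schertzer \cite{MS} showed that the inclusion can be strict even when $\xi_0''(0)>0$.

At zero field the existence of a critical temperature is well known. There $q$ stays at $0$, so the competition described above does not arise, and the monotonicity of $\Gamma$ in $\beta$ is immediate. Chen \cite{C19} used this monotonicity to characterize the critical temperature of the pure $p$-spin model. The rest of the zero-field phase diagram of that model was obtained by Zhou \cite{Z}.

In a field, the phase diagram of the pure $p$-spin model has been computed by the replica method \cite{OF,GNS}. The critical temperature is predicted to rise and then fall with $B$, so no monotonicity in the field should be expected. Monotonicity in the temperature is not automatic either. For spins with values in $\{-1,0,1\}$, cooling is predicted to lead out of the glass phase in some range of parameters \cite{CL}. Theorem \ref{thm:main} rules out such ``inverse freezing'' for all Ising mixed $p$-spin models.

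Proposition \ref{prop:reentrant} uses a perturbation of high degree. Adding a higher-order term that the AT condition does not detect is the idea of \cite{MS}. At zero field, Aronow and Lopatto \cite{AL} showed that a term of very high degree creates a new atom when its variance passes twice the entropy. We use the same mechanism in a field.

\section{The RS phase}\label{sec:RS}

Throughout, $M=\tanh$ and $C=\sech^2=1-M^2$, so that $M'=C$ and $C'=-2MC$. Inside an expectation these functions are evaluated at $X$. We call an even function \emph{radially increasing} if it is non-decreasing on $[0,\infty)$. Both $x/M(x)$ and $1/C(x)$ are radially increasing.

Since $\frac12(M^2)''=C^2-2M^2C$, the heat equation gives
\begin{equation}\label{eq:fprime}
f'(q)=\alpha(q)-1-2\xi''(q)\,\E[M^2C].
\end{equation}
Also $f(0)=\tanh^2h\geq0>f(1)$. Hence roots exist, they are less than $1$, and they are positive if $h>0$.

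For bounded smooth $\varphi$, put
\[
T_\sigma\varphi(x)=e^{-\sigma/2}\sech(x)\,\E\big[(\varphi\cosh)(x+\sqrt\sigma Z)\big].
\]
The heat equation shows that $T_\sigma$ is the Markov semigroup with generator $L=\frac12\partial_x^2+M\partial_x$. By \eqref{eq:gamma}, $\gamma(\cdot,\sigma)=T_\sigma M^2$. Moreover $0<1-\gamma\leq e^{-\sigma/2}$, and all derivatives of $\gamma$ are bounded on $\R\times[0,\infty)$.

\begin{lemma}\label{lem:gamma}
We have
\[
\gamma_\sigma=\tfrac12\gamma_{xx}+M\gamma_x=T_\sigma C^2,\qquad 0<\gamma_\sigma\leq1-\gamma.
\]
Furthermore $\gamma_x=2MC\,w$, where $w(\cdot,\sigma)$ is positive and radially increasing.
\end{lemma}

\begin{proof}
The first claims follow from $LM^2=C^2$ and $0<C^2\leq1-M^2$. For the last, let $W=\sqrt\sigma Z$ and $\tau=\tanh W$, and write $M=M(x)$. We have $\sech(x+W)=\sech x\,\sech W/(1+M\tau)$. Averaging over the sign of $W$ gives
\[
1-\gamma=e^{-\sigma/2}\,\E\Big[\sech W\,\frac{1-M^2}{1-M^2\tau^2}\Big].
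\]
Differentiating in $x$, we obtain $\gamma_x=2MC\,w$ with
\[
w=e^{-\sigma/2}\,\E\,\frac{\sech^3W}{(1-M^2\tau^2)^2}.\qedhere
\]
\end{proof}

It follows that for a root $q$,
\begin{equation}\label{eq:Gammaprime}
\Gamma(q)=q,\qquad\Gamma'(q)=\alpha(q),\qquad0\leq\Gamma'(t)\leq\xi''(t)(1-\Gamma(t))\leq\xi''(t)(1-q).
\end{equation}

We now recall the optimality conditions \cite[Proposition 1.1]{JT}. Given $\mu$, let $(X_s)$ solve $dX_s=\xi''(s)\mu[0,s]u_x(s,X_s)\,ds+\sqrt{\xi''(s)}\,dW_s$ with $X_0=h$, where $(W_s)$ is a Brownian motion. Let
\[
G_\mu(t)=\frac12\int_t^1\xi''(s)\big(\E u_x^2(s,X_s)-s\big)\,ds.
\]
Then $\mu$ is the Parisi measure if and only if it is carried by the minimizers of $G_\mu$. In that case every $q$ in its support satisfies $\E u_x^2(q,X_q)=q$ and $\xi''(q)\E u_{xx}^2(q,X_q)\leq1$.

The next lemma is essentially \cite[Lemma 4.1]{JT}. The short proof by the Poincar\'e inequality is as in \cite{L1}.

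\begin{lemma}\label{lem:criterion}
$(\beta,h)\in RS$ if and only if there is a stable root $q$ for which $V\leq0$ on $[q,1]$. In that case the Parisi measure is $\delta_q$.
\end{lemma}

\begin{proof}
Take $\mu=\delta_q$. Then $u_x(t,\cdot)=M$ for $t\geq q$, and $X_q$ has the law of $X$. So if $\delta_q$ is the Parisi measure, $q$ is a stable root.

Now let $q$ be any stable root. For $t\leq q$ we have $u_x(t,X_t)=\E[M(X_q)\mid X_t]$. By the Gaussian Poincar\'e inequality and the convexity of $\xi'$,
\[
q-\E u_x^2(t,X_t)\leq(\xi'(q)-\xi'(t))\,\E C^2\leq\alpha(q)(q-t)\leq q-t.
\]
Hence $G_\mu$ is non-increasing on $[0,q]$. For $t\geq q$ the diffusion has generator $\xi''(t)L$, so $\E u_x^2(t,X_t)=\Gamma(t)$ and
\begin{equation}\label{eq:GV}
G_\mu(t)-G_\mu(q)=-\tfrac12\beta^2V(t).
\end{equation}
Thus $q$ minimizes $G_\mu$ if and only if $V\leq0$.
\end{proof}

We say that $(\beta,h)$ is \emph{strictly RS} if it has a root $q$ with $\alpha(q)<1$ and $V<0$ on $(q,1]$.

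\begin{lemma}\label{lem:topology}
In $(0,\infty)\times[0,\infty)$, the set $RS$ is closed and the set of strictly RS points is open. If $\xi''(1)<1$, then the root is unique, $\Gamma(t)<t$ on $(q,1]$, and $(\beta,h)$ is strictly RS.
\end{lemma}

\begin{proof}
The functions $f$, $\alpha$, $\Gamma$, $\Gamma'$ and $V$ depend continuously on $(\beta,h,q,t)$. Closedness follows from Lemma \ref{lem:criterion} by passing to a convergent subsequence of stable roots.

Let $(\beta,h)$ be strictly RS with root $q$. By \eqref{eq:fprime}, $f'(q)<0$. Since $f(0)\geq0$ for all parameters, the intermediate value theorem gives a root $\tilde q$ at nearby parameters, with $\tilde q\to q$ as the parameters converge. This includes the case $q=0$. As $\Gamma'(q)=\alpha(q)<1$, there is $\epsilon>0$ such that the perturbed $\Gamma'$ is less than $1$ on $[\tilde q,q+\epsilon]$ for all sufficiently close parameters. Then $\tilde q$ has $\alpha<1$, and the perturbed $V$ is negative on $(\tilde q,q+\epsilon]$. It is negative on $[q+\epsilon,1]$ by uniform convergence.

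If $\xi''(1)<1$, then $f'<0$ by \eqref{eq:fprime} and $\Gamma'<1$ by \eqref{eq:Gammaprime}. The last claim follows.
\end{proof}

\section{A Gaussian moment inequality}\label{sec:moment}

For a Gaussian variable $X$ with mean $h\geq0$ and variance $s>0$, define
\begin{equation}\label{eq:kappa}
\kappa=\frac{\E[XMC]}{\E[M^2C]},\qquad r=\frac{\E[M^2C^2]}{\E[C^2]}.
\end{equation}
Note that $\kappa$ is the mean of $X/M$ under the weight $M^2C$. So by Fact \ref{fact:cheb}, if $\psi$ is radially increasing and $M^2C\psi$ is bounded, then
\begin{equation}\label{eq:cheb}
\E[XMC\,\psi]\geq\kappa\,\E[M^2C\,\psi].
\end{equation}

\begin{proposition}\label{prop:moment}
For all $h\geq0$ and $s>0$, we have $\kappa(1-3r)<1$.
\end{proposition}

\begin{proof}
All the integrands in \eqref{eq:kappa} are even. We may therefore give $X$ the symmetrized density $\rho(x)\propto\cosh(cx)e^{-x^2/2s}$, where $c=h/s$. Consider the even function
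\[
k(x)=-\frac{\rho'(x)}{\rho(x)M(x)}=\frac{x}{sM(x)}-e(x),\qquad e(x)=\frac{c\tanh(cx)}{\tanh x}.
\]
Integration by parts gives $\E\varphi'=\E[kM\varphi]$. The choices $\varphi=xC$, $\varphi=MC$ and $\varphi=MC^2$ yield
\[
\E C=\E[(2+k)XMC],\qquad\E C=\E[(3+k)M^2C],\qquad\E C^2=\E[(5+k)M^2C^2].
\]
Let $k_1,k_2,k_3$ be the means of $k$ under the weights $XMC$, $M^2C$, $M^2C^2$ respectively. Then $2+k_1$, $3+k_2$ and $5+k_3$ are positive, and
\[
\kappa=\frac{3+k_2}{2+k_1},\qquad r=\frac1{5+k_3},\qquad\kappa(1-3r)=\frac{(3+k_2)(2+k_3)}{(2+k_1)(5+k_3)}.
\]
If $k_3\leq-2$ we are done, so assume that $k_3>-2$.

The ratios of consecutive weights are $x/M$ and $1/C$, which are radially increasing. By Fact \ref{fact:cheb}, the three means of any radially increasing function are in non-increasing order. We now use Fact \ref{fact:ratio}. If $c\geq1$, then $k$ is radially increasing, and we set $\delta=0$. If $c<1$, then $c^2\leq e\leq c$. In this case $k\geq-1$, and $k$ differs from a radially increasing function by a function of oscillation at most $c-c^2\leq\frac14$. We then set $\delta=\frac14$. In both cases
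\[
k_1\geq k_2-\delta,\qquad k_2\geq k_3-\delta.
\]
Using these inequalities in turn,
\[
(2+k_1)(5+k_3)-(3+k_2)(2+k_3)\geq4-5\delta+3k_2-(1+\delta)k_3\geq4-8\delta+(2-\delta)k_3.
\]
For $c\geq1$ the right side is $4+2k_3>0$. For $c<1$ it is $2+\frac74k_3\geq\frac14$.
\end{proof}

\section{The AT line}\label{sec:AT}

Fix $B>0$, take $h=\beta B$, and write $D=\beta\,d/d\beta$. The function $f$ is jointly analytic in $(\beta,B,q)$ for $0<q<1$, because $X$ then has positive variance. At a stable root, \eqref{eq:fprime} gives $f'(q)<0$. By the implicit function theorem, every stable root therefore lies on a locally unique analytic branch of roots $q(\beta)$. Along this branch we set
\[
\eta=\xi''(q)\,Dq.
\]
We have $X=\beta(B+\sqrt vZ)$ with $v=\xi_0'(q)$, and $\beta^2Dv=\eta$. Hence, for smooth $\varphi$ with bounded derivatives,
\begin{equation}\label{eq:D}
D\,\E\varphi(X)=\E[X\varphi'(X)]+\frac\eta2\,\E\varphi''(X).
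\end{equation}

\begin{lemma}\label{lem:eta}
At a stable root, $0<\eta\leq\kappa$. If $\alpha(q)=1$, then $\eta=\kappa$ and $D\alpha>0$, where $\alpha$ is evaluated along the branch.
\end{lemma}

\begin{proof}
Apply \eqref{eq:D} to $q=\E M^2$. Since $Dq=\eta\,\E C^2/\alpha$, we obtain
\[
\eta\Big(\big(\alpha^{-1}-1\big)\E C^2+2\E[M^2C]\Big)=2\E[XMC].
\]
This proves that $0<\eta\leq\kappa$, with $\eta=\kappa$ when $\alpha=1$.

Suppose that $\alpha=1$. Recall that $\alpha=\beta^2\xi_0''(q)\E C^2$. The factor $\xi_0''(q)$ has non-negative derivative along the branch, since $\xi_0'''\geq0$ and $Dq>0$. Also $(C^2)'=-4MC^2$ and $\frac12(C^2)''=C^2(10M^2-2)$. So by \eqref{eq:D},
\[
D\log\alpha\geq2-\frac{4\,\E[XMC^2]}{\E C^2}+\kappa(10r-2).
\]
By \eqref{eq:cheb} with $\psi=-C$, we have $\E[XMC^2]\leq\kappa r\,\E C^2$. Therefore
\[
D\log\alpha\geq2\big(1-\kappa(1-3r)\big),
\]
which is positive by Proposition \ref{prop:moment}.
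\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:AT}]
Fix $B>0$, and let $q_0$ be a stable root at $\beta_0$. By Lemma \ref{lem:eta}, the branch through $q_0$ is stable for $\beta$ slightly below $\beta_0$, whether or not $\alpha(q_0)=1$. Let $(\beta_1,\beta_0]$ be the largest interval to which it extends as an analytic branch of stable roots. The branch is increasing, so it has a limit at $\beta_1$. If $\beta_1>0$, this limit is a stable root, and the same reasoning extends the branch below $\beta_1$. Hence $\beta_1=0$.

Any two such branches agree for small $\beta$ by Lemma \ref{lem:topology}, and so they agree on their common domain by analyticity. Thus the stable root is unique. The set $I$ of $\beta$ at which it exists is a nonempty interval with left endpoint $0$, and $q(\beta)$ is analytic and strictly increasing on $I$. At interior points of $I$ we have $\alpha<1$, since otherwise Lemma \ref{lem:eta} would give $\alpha>1$ immediately to the right.

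Next we show that $I$ is bounded. Fix $\beta_0\in I$ and let $\beta\in I$ with $\beta\geq\beta_0$. Then $v=\xi_0'(q(\beta))$ lies in the compact interval $[\xi_0'(q(\beta_0)),\xi_0'(1)]\subset(0,\infty)$. So the density of $B+\sqrt vZ$ on $[-1,1]$ is bounded below by a constant $a>0$, and
\[
1\geq\alpha\geq a\,\beta^2\xi_0''(q(\beta_0))\int_{-1}^1\sech^4(\beta y)\,dy.
\]
The right side grows linearly in $\beta$, which gives the bound.

Let $\bAT(B)=\sup I$. The limit of $q(\beta)$ at $\bAT$ is a stable root. It has $\alpha=1$, since otherwise $I$ would extend further. All other roots on the ray are unstable, so the three cases for $\alpha(\beta,\beta B)$ follow.

Fix $B_0>0$. Near $(\bAT(B_0),B_0)$ the branch is analytic in $(\beta,B)$, and $\partial_\beta\alpha>0$. So the equation $\alpha=1$ has an analytic solution $\beta=b(B)$ near $B_0$. By what we have just proved, $b=\bAT$.

Finally, let $h=0$ and let $q>0$ be a root. Then $\E M=0$, and the Poincar\'e inequality is strict because $M$ is not affine. Hence
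\[
q=\E M^2<\xi'(q)\,\E C^2\leq q\,\xi''(q)\,\E C^2=q\,\alpha(q),
\]
and $q$ is unstable.
\end{proof}

\section{The cooling argument}\label{sec:cooling}

In this section $B\geq0$ is fixed, except where we discuss continuity in $B$. We begin with the inequalities of Theorem \ref{thm:mono}.

\begin{proposition}\label{prop:mono}
Let $\beta\leq\bAT$, $t\in(q(\beta),1]$ and $\sigma=\xi'(t)-\xi'(q(\beta))$. Then
\[
D\Gamma(\beta,t)\geq2\sigma\,\E\gamma_\sigma(X,\sigma)>0\qquad\text{and}\qquad DV(\beta,t)>0.
\]
\end{proposition}

\begin{proof}
If $B=0$, then $X=0$ and $D\sigma=2\sigma$, so the first inequality is an equality. Let $B>0$. Then $D\sigma=2\sigma-\eta$. By \eqref{eq:D} and the equation for $\gamma$ in Lemma \ref{lem:gamma},
\[
D\Gamma=\E[X\gamma_x]+\frac\eta2\E\gamma_{xx}+(2\sigma-\eta)\E\gamma_\sigma=\E[(X-\eta M)\gamma_x]+2\sigma\,\E\gamma_\sigma.
\]
Recall that $\gamma_x=2MCw$, where $w$ is positive and radially increasing. By \eqref{eq:cheb} and Lemma \ref{lem:eta},
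\[
\E[(X-\eta M)\gamma_x]\geq2(\kappa-\eta)\,\E[M^2Cw]\geq0.
\]
This proves the first claim. When we differentiate $V$, the moving lower limit contributes nothing, because $\Gamma(q)=q$. Hence
\[
DV(\beta,t)=\int_q^t\xi_0''(r)\,D\Gamma(\beta,r)\,dr>0.\qedhere
\]
\end{proof}

The domain $(q(\beta),1]$ shrinks on cooling. The next lemma deals with the values of $t$ that leave it.

\begin{lemma}\label{lem:swept}
If $\beta'<\beta\leq\bAT$ and $q(\beta')<t\leq q(\beta)$, then $\Gamma(\beta',t)<t$ and $V(\beta',t)<0$.
\end{lemma}

\begin{proof}
There is $b\in(\beta',\beta]$ with $q(b)=t$. Then $\Gamma(b,t)=t$ and $V(b,t)=0$. By Proposition \ref{prop:mono}, both $\Gamma(\cdot,t)$ and $V(\cdot,t)$ are strictly increasing on $[\beta',b]$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:mono}]
Suppose that $(\beta,\beta B)\in RS$ and $\beta'<\beta$. By Lemma \ref{lem:criterion} and Theorem \ref{thm:AT}, $\beta\leq\bAT$ and $V(\beta,\cdot)\leq0$. Proposition \ref{prop:mono} gives $V(\beta',t)<0$ for $t>q(\beta)$, and Lemma \ref{lem:swept} gives the same for $q(\beta')<t\leq q(\beta)$. Also $\alpha<1$ at $\beta'$. Therefore
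\begin{equation}\label{eq:star}
(\beta,\beta B)\in RS\ \text{ and }\ \beta'<\beta\quad\Longrightarrow\quad(\beta',\beta'B)\text{ is strictly RS}.
\end{equation}

Let $\beta_c(B)=\sup\{\beta:(\beta,\beta B)\in RS\}$. It is positive by Lemma \ref{lem:topology}. For $B>0$ it is finite, since $\beta_c\leq\bAT$. For $B=0$ we have $1-\Gamma(\beta,r)\leq e^{-\xi'(r)/2}$, so that
\[
V(\beta,1)\to\int_0^1\xi_0''(r)(1-r)\,dr>0\qquad\text{as }\beta\to\infty,
\]
and again $\beta_c$ is finite. Since $RS$ is closed, \eqref{eq:star} shows that it meets the ray exactly in $0<\beta\leq\beta_c$. Lemma \ref{lem:criterion} now gives the formula for $\beta_c$ in Theorem \ref{thm:mono}.

Let $B_n\to B$. If $\beta<\beta_c(B)$, then $(\beta,\beta B)$ is strictly RS. By Lemma \ref{lem:topology}, $\beta\leq\beta_c(B_n)$ for large $n$. If $\beta\leq\beta_c(B_n)$ for infinitely many $n$, then $\beta\leq\beta_c(B)$ because $RS$ is closed. Hence $\beta_c$ is continuous.

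The branch $q(\beta)$ continues analytically a little beyond $\bAT$, so the function $\FRS$ in \eqref{eq:FRS} is analytic on $(0,\beta_c+\epsilon)$ for some $\epsilon>0$. For $B=0$ it is simply $\beta^2\xi_0(1)/2$. We have $F=\FRS$ for $\beta\leq\beta_c$. For $\beta_c<\beta<\beta_c+\epsilon$ no point mass is a minimizer, so $F<\FRS$. Thus $F$ is analytic below $\beta_c$ and is not analytic at $\beta_c$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lines}]
Part (1) is immediate from Theorems \ref{thm:main}, \ref{thm:AT} and \ref{thm:mono}.

For (2), consider the set of $\beta\leq\bAT$ such that $\Gamma(\beta,t)<t$ for all $t\in(q(\beta),1]$. It contains all small $\beta$ by Lemma \ref{lem:topology}. It is an interval by Proposition \ref{prop:mono} and Lemma \ref{lem:swept}, and it lies in $(0,\beta_c]$ by Lemma \ref{lem:criterion}. Let $\beta_d$ be its supremum. Given $\beta\in(\beta_d,\bAT]$, choose $\beta'\in(\beta_d,\beta)$ and $t>q(\beta')$ with $\Gamma(\beta',t)\geq t$. Lemma \ref{lem:swept} forces $t>q(\beta)$, and then $\Gamma(\beta,t)>t$ by Proposition \ref{prop:mono}. Since $\Gamma(\beta,1)<1$, the function $V(\beta,\cdot)$ has a local maximum in $(t,1)$.

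For (3), note that $\alpha<1$ at $\beta_c$, but the point $(\beta_c,\beta_cB)$ is not strictly RS, since that is an open condition. So $V(\beta_c,t)=0$ for some $t>q(\beta_c)$. As $V(\beta_c,\cdot)$ is negative just to the right of $q(\beta_c)$, we have $\Gamma(\beta_c,r)>r$ for some $r$. This persists for slightly smaller $\beta$, so $\beta_d<\beta_c$.

By Proposition \ref{prop:mono}, $V(\beta,t)\geq a(\beta-\beta_c)$ for some $a>0$ and all $\beta$ slightly above $\beta_c$. The proof of \cite[Lemma 3.2]{JT} shows that
\[
\Big|\cP(\tilde\mu)-\cP(\mu)-\int G_\mu\,d(\tilde\mu-\mu)\Big|\leq K\Big(\int_0^1|\tilde\mu[0,s]-\mu[0,s]|\,ds\Big)^2,
\]
with $K$ locally bounded in $\beta$. Take $\mu=\delta_{q(\beta)}$ and $\tilde\mu=(1-\epsilon)\mu+\epsilon\delta_t$. By \eqref{eq:GV},
\[
\FRS-F\geq\tfrac12\epsilon\beta^2a(\beta-\beta_c)-K\epsilon^2.
\]
Choosing $\epsilon$ to be a small multiple of $\beta-\beta_c$ gives the lower bound. For the upper bound, $F(\beta,\beta B)$ is convex in $\beta$ by \eqref{eq:parisi}, and it equals $\FRS$ to the left of $\beta_c$. It therefore lies above the tangent line of $\FRS$ at $\beta_c$. Taylor's theorem for $\FRS$ finishes the proof.
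\end{proof}

\section{Reentrance at fixed $h$}\label{sec:reentrant}

We first rewrite $V$. Given a model and a root $q$, let
\[
I(\sigma)=\frac12\int_0^\sigma\big(1-\E\gamma(X,\sigma')\big)\,d\sigma',\qquad J(t)=\frac12\int_q^t\xi''(r)(1-r)\,dr.
\]
Both functions are increasing, and a change of variables gives
\begin{equation}\label{eq:JI}
\tfrac12\beta^2V(t)=J(t)-I\big(\xi'(t)-\xi'(q)\big).
\end{equation}
By Fact \ref{fact:entropy}, $I(\infty)=\E H(X)$, where $H(x)=\log(2\cosh x)-x\tanh x$.

\begin{proof}[Proof of Proposition \ref{prop:reentrant}]
Small values of $\beta$ are covered by Lemma \ref{lem:topology}. Let $\beta\in\{1,2\}$.

\emph{Choice of $h$ and $\lambda$.} Consider first the SK model $\xi_0=t^2/2$, with a root $q$ and the corresponding $X$, $I$, $J$. Since $C(x)\leq4e^{-2x}$, we have $1-q\leq4e^{-2h+2\beta^2}$. For large $h$, therefore,
\begin{equation}\label{eq:small}
\beta^2(1-q)<1.
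\end{equation}
By \eqref{eq:Gammaprime}, this gives $\alpha(q)<1$ and $V<0$ on $(q,1]$. Let
\[
S_\beta=I(\infty)-J(1)=\E H(h+\beta\sqrt qZ)-\tfrac14\beta^2(1-q)^2.
\]
We have $0\leq H(x)\leq(1+2|x|)e^{-2|x|}$, and $H(x)\sim2xe^{-2x}$ as $x\to\infty$. Since $q\to1$ as $h\to\infty$, dominated convergence gives $S_\beta\sim2he^{-2h}e^{2\beta^2}$. Now $e^2<e^8/4$. We can thus fix $h$ so large that \eqref{eq:small} holds for both values of $\beta$ and $0<S_1<S_2/4$. We then fix $\lambda$ with
\[
S_1<\lambda/2<S_2/4.
\]

\emph{The perturbed model.} We mark quantities for $\xi_0=t^2/2+\lambda t^P$ with a subscript $P$, and let $P\to\infty$. The perturbation tends to zero in $C^2$ on compact subsets of $[0,1)$, and $f'(q)<0$. Hence there is a root $q_P\to q$ with $\alpha_P(q_P)<1$. By Theorem \ref{thm:AT} it is the only stable root. Since $1-\gamma\leq e^{-\sigma/2}$, we have $I_P\to I$ uniformly on $[0,\infty]$. With $y=t^{P-1}$,
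\[
\int_0^tP(P-1)r^{P-2}(1-r)\,dr=y\big(1+(P-1)(1-t)\big)\leq y(1-\log y).
\]
It follows that
\begin{equation}\label{eq:JP}
J_P(1)\to J(1)+\tfrac12\beta^2\lambda,\qquad J_P(t)\leq J(t)+\tfrac12\beta^2\lambda\,y(1-\log y)+o(1),
\end{equation}
where the second estimate is uniform in $t$ on any interval $[t_0,1]$ with $t_0>q$.

\emph{The case $\beta=1$.} By \eqref{eq:JI} and \eqref{eq:JP},
\[
\tfrac12V_P(1)\geq J_P(1)-I_P(\infty)\to\lambda/2-S_1>0.
\]
So $(1,h)\notin RS$ for large $P$, by Lemma \ref{lem:criterion}.

\emph{The case $\beta=2$.} Fix $t_0\in(q,1)$. For large $P$, \eqref{eq:Gammaprime} and \eqref{eq:small} give $\Gamma_P'<1$ on $[q_P,t_0]$, so $V_P\leq0$ there. Let $t\in[t_0,1]$ and $\sigma_P=\xi_P'(t)-\xi_P'(q_P)$.

If $y\leq P^{-1/2}$, we use \eqref{eq:JP} and $\sigma_P\geq\beta^2(t-q_P)$. These give $V_P(t)\leq V(t)+o(1)$ uniformly in such $t$, and $\max_{[t_0,1]}V<0$.

If $y>P^{-1/2}$, then $\sigma_P\geq\beta^2\lambda(\sqrt P-Pq_P^{P-1})\to\infty$. Hence, uniformly in such $t$,
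\[
\tfrac12\beta^2V_P(t)\leq J_P(1)-I(\infty)+o(1)=2\lambda-S_2+o(1),
\]
and $2\lambda-S_2<0$.

Thus $V_P\leq0$ on $[q_P,1]$ for large $P$, and $(2,h)\in RS$.
\end{proof}

\section{Appendix}\label{sec:appendix}

The first fact is Chebyshev's correlation inequality.

\begin{fact}\label{fact:cheb}
If $\varphi$ and $\psi$ are radially increasing and square integrable under a probability measure on $\R$, then their covariance is non-negative.
\end{fact}

\begin{proof}
Integrate $(\varphi(x)-\varphi(y))(\psi(x)-\psi(y))\geq0$ against the product measure.
\end{proof}

Square integrability holds in all our applications, because the measures have Gaussian tails and the functions grow at most exponentially.

\begin{fact}\label{fact:ratio}
Let $e(x)=c\tanh(cx)/\tanh x$. If $c\geq1$, then $-e$ is radially increasing. If $0\leq c\leq1$, then $c^2\leq e\leq c$.
\end{fact}

\begin{proof}
For $c,x>0$ we have $xe'/e=2cx/\sinh(2cx)-2x/\sinh(2x)$. This is non-positive for $c\geq1$, because $y/\sinh y$ is decreasing. For $c\leq1$ and $x>0$, concavity and monotonicity of $\tanh$ give $c\tanh x\leq\tanh(cx)\leq\tanh x$.
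\end{proof}

The last fact is a case of the relation between entropy and mean square error in Gaussian channels \cite{GSV}.

\begin{fact}\label{fact:entropy}
For all $x$, we have $\frac12\int_0^\infty(1-\gamma(x,\sigma))\,d\sigma=H(x)$.
\end{fact}

\begin{proof}
Since $H'=-xC$, we have $LH=-C/2$. Hence $\partial_\sigma T_\sigma H=-\frac12(1-\gamma)$. The function $H\cosh$ is bounded, so $T_\sigma H\to0$ as $\sigma\to\infty$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AT} J.~R.~L. de Almeida and D.~J. Thouless. Stability of the Sherrington--Kirkpatrick solution of a spin glass model. \emph{J. Phys. A} 11 (1978).

\bibitem{AL} P.~M. Aronow and P. Lopatto. Replica symmetry breaking at arbitrary depth. arXiv:2609.05317.

\bibitem{AC} A. Auffinger and W.-K. Chen. The Parisi formula has a unique minimizer. \emph{Comm. Math. Phys.} 335 (2015).

\bibitem{C17} W.-K. Chen. Variational representations for the Parisi functional and the two-dimensional Guerra--Talagrand bound. \emph{Ann. Probab.} 45 (2017).

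\bibitem{C19} W.-K. Chen. Phase transition in the spiked random tensor with Rademacher prior. \emph{Ann. Statist.} 47 (2019).

\bibitem{CL} A. Crisanti and L. Leuzzi. Stable solution of the simplest spin model for inverse freezing. \emph{Phys. Rev. Lett.} 95 (2005).

\bibitem{FP} S. Franz and G. Parisi. Recipes for metastable states in spin glasses. \emph{J. Phys. I France} 5 (1995).

\bibitem{GNS} P. Gillin, H. Nishimori and D. Sherrington. Multispin Ising spin glasses with ferromagnetic interactions. \emph{J. Phys. A} 34 (2001).

\bibitem{GSV} D. Guo, S. Shamai and S. Verd\'u. Mutual information and minimum mean-square error in Gaussian channels. \emph{IEEE Trans. Inform. Theory} 51 (2005).

\bibitem{JT} A. Jagannath and I. Tobasco. Some properties of the phase diagram for mixed $p$-spin glasses. \emph{Probab. Theory Related Fields} 167 (2017). arXiv:1504.02731.

\bibitem{L1} P. Lopatto. Replica symmetry up to the de Almeida--Thouless line in the Sherrington--Kirkpatrick model. arXiv:2604.11921.

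\bibitem{L2} P. Lopatto. Parisi measure of the Sherrington--Kirkpatrick model with external field. arXiv:2610.00127.

\bibitem{MS} J.-C. Mourrat and A. Schertzer. On the local nature of the de Almeida--Thouless line for mixed $p$-spin glasses. arXiv:2602.04383.

\bibitem{OF} V.~M. de Oliveira and J.~F. Fontanari. Replica analysis of the $p$-spin interactions Ising spin-glass model. \emph{J. Phys. A} 32 (1999).

\bibitem{P} D. Panchenko. The Parisi formula for mixed $p$-spin models. \emph{Ann. Probab.} 42 (2014).

\bibitem{T06} M. Talagrand. The Parisi formula. \emph{Ann. of Math.} 163 (2006).

\bibitem{T11} M. Talagrand. \emph{Mean Field Models for Spin Glasses, Volume I}. Springer, 2011.

\bibitem{Ton} F.~L. Toninelli. About the Almeida--Thouless transition line in the Sherrington--Kirkpatrick mean-field spin glass model. \emph{Europhys. Lett.} 60 (2002).

\bibitem{Z} Y. Zhou. On the Gardner transition in the Ising pure $p$-spin glass II. arXiv:2608.06523.

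\end{thebibliography}
\end{document}
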